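\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\title[Defects in the one-dimensional Fermi sea]{Perfect transmission and sharp decay of Friedel oscillations for defects in the one-dimensional Hartree Fermi sea}
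\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the zero-temperature Hartree equation on the line, the linear response of the Fermi sea diverges at twice the Fermi momentum $k_F$. We solve the nonlinear defect problem for repulsive short-range interactions and defects of any size. There is exactly one bounded self-consistent potential. Its reflection coefficient is $(b+o(1))/\log(1/|k-k_F|)$, so every defect is transparent at the Fermi energy. The Friedel oscillations decay like $1/(|x|\log^2|x|)$, with amplitude and phase given by the same constant $b$. Both rates are attained.
\end{abstract}
\maketitle

\section{Introduction}
The Hartree, or reduced Hartree--Fock, equation
\begin{equation}\label{rhf}
H=-\frac{d^2}{dx^2}+V,\qquad V=W+w*(\rho_\gamma-\rho_0),\qquad
1_{(-\infty,1)}(H)\le\gamma\le 1_{(-\infty,1]}(H)
\end{equation}
is the basic mean-field model of a one-dimensional metal with a defect. Here $W$ is the defect potential, $w$ is the interaction, $\gamma$ is a self-adjoint operator on $L^2(\R)$, and $\rho_\gamma(x)=\gamma(x,x)$. We have scaled the Fermi momentum to $1$, so the free density is $\rho_0=1/\pi$.

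Write $\hat f(q)=\int f(x)e^{-iqx}dx$ and $\jp{x}=(1+x^2)^{1/2}$. We always assume that $w$ is an even real finite measure, that $W$ is real, and that
\begin{equation}\label{ass}
\int|x|^3\,d|w|<\infty,\qquad \hat w\ge0,\qquad g:=\hat w(2)>0,\qquad |W(x)|\le A\jp{x}^{-2}.
\end{equation}
Contact, Yukawa and Gaussian repulsions are included. Neither $w$ nor $A$ is assumed small.

For $V\in L^1(\R)$, let $f_\pm(x,k)\sim e^{\pm ikx}$, $x\to\pm\infty$, be the Jost solutions. The transmission and reflection coefficients are defined for $k>0$ by $tf_\mp=\overline{f_\pm}+r_\pm f_\pm$. Without interaction, a compactly supported defect produces the Friedel oscillation \cite{Fr}
\[
\rho_\gamma(x)-\rho_0=\frac{\im(r_+(1)e^{2ix})+o(1)}{2\pi x},\qquad x\to+\infty .
\]
With interaction, this tail enters $V$. It is a Wigner--von Neumann potential \cite{vNW} in exact resonance with the Fermi energy, so it changes the reflection coefficient that produced it. In perturbation theory the resonance appears through the Lindhard function
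\[
\chi(q)=\frac1{2\pi q}\log\Big|\frac{q+2}{q-2}\Big|,
\]
which is infinite at $q=\pm2$. Frank, Lewin, Lieb and Seiringer proved the following.

\begin{theorem}\cite[Theorem 2.5]{FLLS}\label{thmFLLS}
Let $V\in L^1(\R)\cap L^\infty(\R)$ be real. Let $E(V)$ be the energy of the Fermi sea of $-d^2/dx^2+V$ relative to the free one, with the term $\rho_0\int V$ removed. Then
\[
\lim_{\lambda\to0}\lambda^{-2}E(\lambda V)=-\frac1{4\pi}\int\chi(q)|\hat V(q)|^2dq .
\]
\end{theorem}

Because of this divergence, the positive density Lieb--Thirring inequality of \cite{FLLS} fails on the line in the form it has in higher dimensions. For the same reason, dimension one is excluded from the zero-temperature theory of Lewin and Sabin \cite{LS}. For \eqref{rhf} it is not even clear that $V$ is short range.

{\bf Question 1:} Does the self-consistent potential have scattering data at the Fermi energy, and if so, how much does the defect reflect there?

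The answer is that it does not reflect at all, however strong it is.

\begin{theorem}\label{thm1}
Assume \eqref{ass}. Then \eqref{rhf} has exactly one solution with $V\in L^\infty(\R)$. For this solution, $V$ and $\rho_\gamma-\rho_0$ are integrable, and the limits
\begin{equation}\label{refl}
b_\pm=\lim_{k\to1}r_\pm(k)\log\frac1{|k-1|}
\end{equation}
exist and are finite, with $|b_+|=|b_-|$. In particular $|t(1)|=1$.
\end{theorem}

Since $r_\pm(1)=0$, the usual Friedel tail is absent.

{\bf Question 2:} What is the true decay of the displaced density $\rho_\gamma-\rho_0$?

\begin{theorem}\label{thm2}
For the solution in Theorem \ref{thm1},
\[
\rho_\gamma(x)-\rho_0=\frac2g\,\frac{\im(b_\pm e^{2i|x|})+o(1)}{|x|\log^2|x|},\qquad x\to\pm\infty .
\]
Moreover $V=g(\rho_\gamma-\rho_0)+O(\jp{x}^{-2+\epsilon})$ for every $\epsilon>0$.
\end{theorem}

The rates in both theorems are attained by weak defects and also by strong ones.

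\begin{theorem}\label{thm3}
\begin{enumerate}
\item For the defect $\lambda W$ one has $b_+=-2\pi ig^{-1}\lambda\hat W(2)+o(\lambda)$ as $\lambda\to0$.
\item Let $w=g\delta$. If $W\ge0$ is nonzero, is supported in $[-d,d]$, and satisfies $d^2+d^{3/2}\|W\|_2\le\frac1{100}$, then $b_\pm\ne0$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{itemize}
\item Part (2) covers narrow rectangular barriers with $\int W$ arbitrarily large. We do not classify the defects with $b_\pm=0$.
\item The limit \eqref{refl} comes from an exact identity. Put $U=V-g(\rho_\gamma-\rho_0)$. Then for all $k>0$ with $k\ne1$,
\begin{equation}\label{exact}
\big(1+g\chi(2k)\big)r_+(k)=\frac{a(k)}{4k^2},\qquad a(k)=t(k)^2\int U\,(f_-^2)'\,dy .
\end{equation}
For a contact interaction, $U=W$.
\item Uniqueness holds without any condition at infinity. The solution is the limit of the energy minimizers on circles of length $(2n+1)\pi$.
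\end{itemize}
\end{remark}

We now describe earlier work. For the reduced Hartree--Fock model, Canc\`es, Deleurence and Lewin \cite{CDL} treated defects in insulators. Levitt \cite{Le} proved screening of small defects at positive temperature. Canc\`es, Cao and Stoltz \cite{CCS} constructed ground states for slice-like defects in the three-dimensional Fermi sea and observed Friedel oscillations numerically. To our knowledge, neither question above had a rigorous answer, even for small $W$.

In physics, Matveev, Yue and Glazman \cite{MYG} explained the Kane--Fisher effect \cite{KF} by scattering from Friedel oscillations. To first order in the interaction, the direct term increases the transmission and the exchange term decreases it \cite{Ma}. Self-consistent versions are discussed formally or numerically in \cite{PG,MMSS}. Linear screening with a divergent dielectric function is studied in \cite{CMV}, and formal linearization of \eqref{rhf} in $W$ does suggest the rates above. Our theorems show that they hold for the full equation at every strength. They concern the model without exchange, and make no claim about the many-body Luttinger liquid.

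The main difficulty is the lack of a small parameter. Convexity gives only $V=O(1/x)$ on average, a size at which solutions can grow like a power and the Fermi energy can be an eigenvalue. In Section \ref{secgrowth} we rule this out with the trial state of Peierls \cite{Pe} and Pr\"ufer variables, used as in \cite{KLS}. In Section \ref{secred} we show that any interaction acts like the contact interaction $g\delta$, up to a short-range potential. In Section \ref{seclax} we use the Gelfand--Dickey equation \cite{GD} for the diagonal Green function to build a Lax matrix from the occupied states. Such matrices are classical for constrained harmonic motion \cite{DLT}, and the resolvent equation is a standard tool for gap equations \cite{BD}. Here they yield a differential inequality in the logarithm of the energy scale, which closes for large data.

\section{Preparations}
The constants $C,c>0$ depend only on $w$, $A$ and $\epsilon$, unless stated otherwise. An estimate containing $\epsilon$ holds for every small $\epsilon>0$, so $\epsilon$ may change from line to line. We write $H_0=-d^2/dx^2$ and $\gamma_0=1_{(-\infty,1)}(H_0)$. An operator $\gamma$ satisfying the last condition in \eqref{rhf} is called a {\it Fermi state} of $H$.

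\begin{lemma}\label{lemrho}
Let $V$ be real and bounded, on $\R$ or on a circle of length at least $1$. The density of any Fermi state of $H_0+V$ is bounded, and it is at most $C(1+\|V\|_2^{2/3})$.
\end{lemma}
\begin{proof}
We have $H+\omega^2\ge\frac12(H_0+\omega^2)$ for $\omega^2=1+2\|V\|_\infty$. By the Gagliardo--Nirenberg inequality this also holds for $\omega=C(1+\|V\|_2^{2/3})$. Hence
\[
\gamma\le(1+\omega^2)(H+\omega^2)^{-1}\le2(1+\omega^2)(H_0+\omega^2)^{-1}.
\]
The kernel of the last operator is at most $C\omega$ on the diagonal.
\end{proof}

\begin{lemma}\label{lemloc}
For $j=1,2$, let $\gamma_j$ be a Fermi state of $H_j=H_0+V_j$ with density $\rho_j$, where $V_j$ is real and bounded. Let $\phi\in C_c^\infty(\R)$ be real. Let $0\le\tilde\gamma\le1$ have density $\tilde\rho$, with $\Tr(H_0+1)\phi\tilde\gamma\phi<\infty$. Then
\[
\int\phi^2(V_1-V_2)(\rho_1-\tilde\rho)\le\Tr(H_2-1)\phi(\tilde\gamma-\gamma_2)\phi+\int\phi'^2(\rho_1+\rho_2).
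\]
In particular,
\begin{equation}\label{mono}
\int\phi^2(V_1-V_2)(\rho_1-\rho_2)\le\int\phi'^2(\rho_1+\rho_2).
\end{equation}
\end{lemma}
\begin{proof}
Put $\mathcal T_j(\tilde\gamma)=\Tr(H_j-1)\phi\tilde\gamma\phi$, in the form sense, and $e_j=\Tr\phi(H_j-1)_-\phi$. Since $H_j-1\ge-(H_j-1)_-$ and $0\le\tilde\gamma\le1$, we have $\mathcal T_j(\tilde\gamma)\ge-e_j$.

The IMS formula \cite{CFKS} reads
\[
\langle\phi u,(H_j-1)\phi u\rangle=\re\langle\phi^2u,(H_j-1)u\rangle+\|\phi'u\|^2.
\]
Together with $(H_j-1)\gamma_j=-(H_j-1)_-$, it gives $\mathcal T_j(\gamma_j)=-e_j+\int\phi'^2\rho_j$. Therefore
\[
\mathcal T_1(\tilde\gamma)\ge\mathcal T_1(\gamma_1)-\int\phi'^2\rho_1,\qquad
\mathcal T_2(\gamma_1)\ge\mathcal T_2(\gamma_2)-\int\phi'^2\rho_2 .
\]
Add these and use $\mathcal T_1(\tilde\gamma)-\mathcal T_2(\tilde\gamma)=\int\phi^2(V_1-V_2)\tilde\rho$, and the same identity for $\gamma_1$.
\end{proof}

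For a bounded real function $f$,
\[
\int\phi^2f\,(w*f)=\langle\phi f,w*(\phi f)\rangle+\frac12\iint(\phi(x)-\phi(x-s))^2f(x)f(x-s)\,w(ds)\,dx .
\]
Also $\|\phi-\phi(\cdot-s)\|_2\le|s|\|\phi'\|_2$, and $\|w*h\|_2^2\le\|\hat w\|_\infty\langle h,w*h\rangle$ because $\hat w\ge0$. It follows that
\begin{equation}\label{pos}
c\|\phi\,(w*f)\|_2^2\le\int\phi^2f\,(w*f)+C\|f\|_\infty^2\|\phi'\|_2^2 .
\end{equation}

From here to the end of Section \ref{seclax}, $(V,\gamma)$ is any solution of \eqref{rhf} with $V$ bounded. We write
\[
\rho=\rho_\gamma,\qquad \nu=\rho-\rho_0,\qquad U=V-g\nu .
\]

\begin{proposition}\label{propcoul}
We have
\begin{equation}\label{l2}
\|w*\nu\|_2^2\le C\|W\|_1\|\nu\|_\infty,\qquad \|\rho\|_\infty+\|V\|_\infty+\|V\|_2\le C,
\end{equation}
and for $X\ge1$,
\begin{equation}\label{coul}
\int_{X\le|x|\le2X}V^2\,dx\le C/X .
\end{equation}
\end{proposition}
\begin{proof}
Use \eqref{mono} with $V_1=V$, $V_2=0$, and \eqref{pos} with $f=\nu$. This gives
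\[
c\|\phi\,(w*\nu)\|_2^2\le\|\nu\|_\infty\int\phi^2|W|+C(1+\|\nu\|_\infty^2)\|\phi'\|_2^2 .
\]
Take $\phi=\psi(\cdot/X)$ with $0\le\psi\le1$ and $\psi=1$ near $0$. Letting $X\to\infty$ gives the first bound in \eqref{l2}. Lemma \ref{lemrho} then gives $\|\rho\|_\infty\le C(1+\|\rho\|_\infty^{1/3})$, and the second bound follows. For \eqref{coul}, take $\psi$ supported in $\frac12\le|x|\le4$ and equal to $1$ on $1\le|x|\le2$.
\end{proof}

Next we recall some Weyl theory; see \cite{Te}. For a solution of $-u''+Vu=zu$, put $\vec u=(u,u')^T$. The transfer matrix is defined by $\vec u(x)=T(x,y;z)\vec u(y)$. For $z\notin\sigma(H)$, let $u_\pm$ be solutions that are square integrable at $\pm\infty$, with $u_+u_-'-u_+'u_-=1$. The Green function is symmetric, and $G(x,y)=u_+(x)u_-(y)$ for $x\ge y$. We write $G(x)=G(x,x)$ and
\[
\bK_\pm=\vec u_\pm\vec u_\pm^{\,T},\qquad \bM=\tfrac12(\vec u_+\vec u_-^{\,T}+\vec u_-\vec u_+^{\,T}).
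\]
The Weyl matrix $\bM(x,z)$ is a matrix Herglotz function of $z$, with $M_{11}=G(x)$. Its measure $\bmu_x$ satisfies
\begin{equation}\label{meas}
d\bmu_x(E)=T(x,0;E)\,d\bmu_0(E)\,T(x,0;E)^T .
\end{equation}
The $(1,1)$ entry of $\bmu_x(I)$ is the diagonal of the kernel of $1_I(H)$, and
\begin{equation}\label{ward}
\im z\int\big(|G(x,y)|^2+|\partial_yG(x,y)|^2\big)dx=\tr\im\bM(y,z).
\end{equation}
For $V=0$ and $z=k^2$ with $\im k>0$, we have $G_0(x,y)=G_0e^{ik|x-y|}$, where $G_0=i/(2k)$. The free Weyl matrix is $\bM_0=\diag(G_0,zG_0)$.

For symmetric $2\times2$ matrices $\bX(x)$, consider the system
\begin{equation}\label{sys}
X_{11}'=2X_{12},\qquad X_{12}'=X_{22}+(V-z)X_{11}+h,\qquad X_{22}'=2(V-z)X_{12}.
\end{equation}
When $h=0$, its solutions are $\bX(x)=T(x,y;z)\bX(y)T(x,y;z)^T$. They include $\bK_\pm$ and $\bM$.

Finally, fix $E_0\le C$ with $E_0\ge1+\|V\|_\infty$ and $\rho_0/E_0<2/g$. Let $\Gamma$ be the positively oriented boundary of the rectangle $[-E_0,1]\times[-1,1]$. For $z\in\Gamma\setminus\{1\}$ put $\eta=\min(1,|z-1|)$, and define
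\[
\cI[h]=-\frac1{2\pi i}\oint_\Gamma h(z)\,dz .
\]

\section{Growth of solutions at the Fermi energy}\label{secgrowth}
We first show that the resonant part of $V$ is smaller than \eqref{coul} allows.

\begin{lemma}\label{lempei}
As $X\to\infty$,
\[
\sup_{X\le x\le2X}\Big|\int_X^xV(y)e^{2iy}dy\Big|\to0,
\]
at a rate depending only on $w$ and $A$. The same holds on the negative half-line.
\end{lemma}
\begin{proof}
Fix a real $\psi\in C_c^\infty(\frac12,4)$ and put $\phi=\psi(\cdot/X)$. Until the last paragraph of the proof, constants may depend on $\psi$. Let $X\ge4$ and $\tau=1/(X\sqrt{\log X})$. Define $\vartheta(s)\in[0,\pi/6]$ by $\sin\vartheta=\tau/s$ for $X^{-1/2}\le s\le1$, and $\vartheta=0$ for $0<s<X^{-1/2}$. For $\alpha\in\R$ put
\[
p_s=e^{i(s-1)x},\qquad \tilde p_s=\cos\vartheta\,e^{i(s-1)x}+\sin\vartheta\,e^{i\alpha}e^{i(s+1)x},
\]
\[
\tilde\gamma=\gamma_0+\frac1{2\pi}\int_0^1\big(|\tilde p_s\rangle\langle\tilde p_s|-|p_s\rangle\langle p_s|\big)ds .
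\]
This is $\gamma_0$ conjugated by a unitary that rotates the momenta $s-1$ and $s+1$ into each other. So it is a projection. Its density is $\rho_0+\delta\cos(2x+\alpha)$, where
\[
\delta=\frac1\pi\int_0^1\sin\vartheta\cos\vartheta\,ds\ge c\tau\log X .
\]
Integration by parts gives $\langle\phi e^{i(s-1)x},(H_0-1)\phi e^{i(s+1)x}\rangle=O(1/X)$. Hence
\[
\Tr(H_0-1)\phi(\tilde\gamma-\gamma_0)\phi\le\frac1{2\pi}\int_0^14s\sin^2\vartheta\,ds\int\phi^2+\frac CX
\le CX\tau^2\log X+\frac CX\le\frac CX .
\]
By \eqref{pos} and \eqref{ass}, $\int\phi^2V\nu\ge-C/X$. Lemma \ref{lemloc} with $V_1=V$, $V_2=0$ therefore gives
\[
-\delta\int\phi^2V\cos(2x+\alpha)\,dx\le C/X .
\]
Since $\alpha$ is arbitrary, $|\int\phi^2Ve^{2ix}dx|\le C/\sqrt{\log X}$.

Given $\epsilon'>0$, choose finitely many $\psi$ such that each $1_{[1,\sigma]}$, $1\le\sigma\le2$, is within $\epsilon'$ in $L^2$ of some $\psi^2$. By \eqref{coul} and the Cauchy--Schwarz inequality, replacing the indicator by $\psi^2$ changes the integral by at most $C\epsilon'$. This proves the lemma.
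\end{proof}

\begin{proposition}\label{propgreen}
The point $1$ is not an eigenvalue of $H$. For $z\in\Gamma\setminus\{1\}$ and $i,j\in\{0,1\}$,
\begin{align}
\|T(x,y;z)\|&\le C\jp{x-y}^\epsilon &&\text{if }|x-y|\le\eta^{-1/2},\label{T}\\
|\partial_x^i\partial_y^jG(x,y)|&\le C\eta^{-\epsilon}(1+\eta|x-y|)^{-2}&&\text{if }x\ne y.\label{G}
\end{align}
\end{proposition}
\begin{proof}
For a real solution at $z=1$, write $u=R\sin\theta$ and $u'=R\cos\theta$. Then
\[
(\log R)'=\tfrac12V\sin2\theta,\qquad \theta'=1-V\sin^2\theta .
\]
By \eqref{coul}, the variation of $\theta(x)-x$ on $[X,2X]$ is at most $C$. Integrating by parts and using Lemma \ref{lempei}, we find that the oscillation of $\log R$ on $[X,2X]$ tends to $0$, uniformly in the solution. The same is true on $[-2X,-X]$. Summing over dyadic intervals gives
\begin{equation}\label{T1}
\|T(x,y;1)\|\le C\jp{x-y}^\epsilon\qquad\text{for all }x,y .
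\end{equation}
Every solution with $z$ bounded satisfies $|\vec u(s)|^2\le C\int_s^{s+1}|u|^2$. So \eqref{T1} shows that no nonzero solution at $z=1$ is in $L^2$.

Where $\eta=1$, the point $z$ is at distance at least $1$ from $\sigma(H)$, and \eqref{T}, \eqref{G} are standard. By conjugation it remains to treat $z=1+i\eta$. Put $L=\eta^{-1/(1+\epsilon)}$. Duhamel's formula, \eqref{T1} and Gronwall's inequality give the bound in \eqref{T} for $|x-y|\le L$, because $\eta L^{1+\epsilon}=1$.

Let $m_\pm=\pm u_\pm'/u_\pm$. Then
\[
\im m_+(y)=\frac{\eta}{|u_+(y)|^2}\int_y^\infty|u_+|^2\ge c\eta L^{1-2\epsilon}(1+|m_+(y)|^2)\ge c\eta^{3\epsilon}(1+|m_+(y)|^2),
\]
and likewise for $m_-$. Thus $c\eta^{3\epsilon}\le\im m_\pm\le|m_\pm|\le C\eta^{-3\epsilon}$. The function $\int_x^\infty|u_+|^2$ has logarithmic derivative $-\eta/\im m_+(x)$. It follows that
\[
|u_+(x)/u_+(y)|^2\le C\eta^{-6\epsilon}\exp(-c\eta^{1+3\epsilon}(x-y)),\qquad x\ge y .
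\]
Since $u_+u_-=-1/(m_++m_-)$, this gives \eqref{G} after renaming $\epsilon$.
\end{proof}

Consequently $\gamma=1_{(-\infty,1)}(H)$, the measures $\bmu_x$ have no atom at $1$, and $\rho(x)=\cI[G(x)]$.

\section{Reduction to a contact interaction}\label{secred}
In this section we prove that $U$ is short range. Put
\[
V_\eta(x)=\int(1+\eta|x-y|)^{-2}|V(y)|\,dy .
\]
Write $G(x)=G_0+G_1(x)+G_2(x)$, where $G_1(x)=-\int G_0(x,y)^2V(y)\,dy$. The resolvent identity and \eqref{G} give
\begin{equation}\label{born}
|G(x)-G_0|+|G'(x)|\le C\eta^{-\epsilon}V_\eta(x),\qquad |G_2(x)|\le C\eta^{-\epsilon}V_\eta(x)^2 .
\end{equation}
We have $\hat G_1(q)=2G_0\hat V(q)/(4z-q^2)$. Collapsing $\Gamma$ onto the real axis gives
\[
\cI\Big[\frac{2G_0}{q^2-4z}\Big]=\frac2\pi\,{\rm p.v.}\!\int_0^1\frac{dp}{q^2-4p^2}=\chi(q).
\]
So $\hat\nu=-\chi\hat V+\hat N$, where $N=\cI[G_2]$. Substituting $\hat V=\hat W+\hat w\hat\nu$, we obtain
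\begin{equation}\label{nuhat}
\hat\nu=(1-\hat w\kappa)\hat N-\kappa\hat W,\qquad \kappa=\frac{\chi}{1+\hat w\chi}.
\end{equation}

We need the inverse Fourier transforms of four multipliers:
\[
\kappa,\qquad \kappa_1=(\hat w-g)\kappa,\qquad \beta=(\hat w-g)(1-\hat w\kappa),\qquad \beta_1=\frac{\beta}{4-q^2}.
\]
Away from $q=\pm2$, the function $\kappa$ and its first two derivatives are $O(\jp q^{-2})$. Near $\pm2$, $\kappa=1/(\hat w+1/\chi)$ is continuous, and
\[
|\kappa^{(j)}(q)|\le C|q\mp2|^{-j}\big(\log|q\mp2|\big)^{-2},\qquad j=1,2 .
\]
Also $\hat w\in C^3$ and $\hat w(\pm2)=g$. Hence $\kappa$ and $\beta_1$ belong to $W^{1,1}(\R)$, and $\kappa_1$ belongs to $W^{2,1}(\R)$. Therefore
\begin{equation}\label{kernels}
|\check\kappa|+|\check\beta_1|\le C\jp x^{-1},\qquad |\check\kappa_1|\le C\jp x^{-2},\qquad \check\beta=w-g\delta+O(\jp x^{-2}).
\end{equation}

\begin{lemma}\label{lemnu}
We have $|N|+|\nu|+|\nu'|+|V|\le C\jp x^{-1+\epsilon}$, and
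\begin{equation}\label{Veta}
V_\eta(x)+|G'(x)|\le C\eta^{-\epsilon}(1+\eta|x|)^{-1+\epsilon}.
\end{equation}
\end{lemma}
\begin{proof}
If $\eta|x|\le1$, summing \eqref{coul} over dyadic intervals gives $V_\eta(x)\le C\log(2/\eta)$. If $\eta|x|>1$, the region $|y-x|\le|x|/2$ contributes at most $C(\eta|x|)^{-1/2}$, by the Cauchy--Schwarz inequality. The rest contributes at most $C(\eta|x|)^{-2}\log(2+|x|)$. Thus
\[
V_\eta(x)\le C\eta^{-\epsilon}(1+\eta|x|)^{-1/2}.
\]
By \eqref{born}, $|N(x)|\le C\int_0^1\eta^{-\epsilon}(1+\eta|x|)^{-1}d\eta\le C\jp x^{-1+\epsilon}$. Now \eqref{nuhat} and \eqref{kernels} give the bound on $\nu$, and hence the bound on $V$. Inserting the latter in the definition of $V_\eta$ and using \eqref{born} gives \eqref{Veta}. Finally $\nu'=\cI[G']$.
\end{proof}

\begin{proposition}\label{propU}
We have $|U(x)|\le C\jp x^{-2+\epsilon}$.
\end{proposition}
\begin{proof}
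We first show that
\begin{equation}\label{press}
|N''+4N|\le C\jp x^{-2+\epsilon}.
\end{equation}
The system \eqref{sys} for $\bM$ gives $(\frac12G''+2zG-VG)'=VG'$. Also $\frac12G_1''+2zG_1=VG_0$. Subtracting and applying $\cI$, we get, in distributions,
\[
\big(\tfrac12N''+2N+2\,\cI[(z-1)G_2]-V\nu\big)'=W\nu'+(w*\nu)\nu' .
\]
By \eqref{born} and \eqref{Veta},
\[
|\cI[(z-1)G_2]|\le C\int_0^1\eta^{1-\epsilon}(1+\eta|x|)^{-2+\epsilon}d\eta\le C\jp x^{-2+\epsilon}.
\]
Since $w$ is even, $(w*\nu)\nu'=\Theta'$, where
\[
\Theta(x)=\frac12\int\Big(\nu(x)\nu(x+s)-\int_x^{x+s}\nu'(y)\nu(y-s)\,dy\Big)w(ds).
\]
By Lemma \ref{lemnu}, the integrand is at most $C\jp s^3\jp x^{-2+\epsilon}$. Hence
\[
\tfrac12N''+2N=Z+O(\jp x^{-2+\epsilon}),\qquad Z'=W\nu'=O(\jp x^{-3+\epsilon}).
\]
The limits $Z(\pm\infty)$ vanish, as one sees by integrating against translates of a test function and using $N\to0$. This proves \eqref{press}. Interpolation between $N$ and $N''$ also gives $|N'|\le C\jp x^{-1+\epsilon}$.

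By \eqref{nuhat}, $U=W-\check\kappa_1*W+\check\beta*N$. The first two terms are $O(\jp x^{-2})$. To estimate the third at a point $x$ with $|x|\ge2$, let $\phi(y)=\psi((y-x)/|x|)$. Here $\psi$ is a fixed cutoff, supported in $[-\frac12,\frac12]$ and equal to $1$ on $[-\frac14,\frac14]$. By \eqref{kernels} and \eqref{ass},
\[
|\check\beta*((1-\phi)N)(x)|\le C|x|^{-3}+C\int_{|x-y|\ge|x|/4}\frac{\jp y^{-1+\epsilon}}{|x-y|^2}\,dy\le C|x|^{-2+\epsilon}.
\]
On the other hand,
\[
\check\beta*(\phi N)=\check\beta_1*\big(\phi(N''+4N)+2\phi'N'+\phi''N\big).
\]
The function in parentheses is $O(|x|^{-2+\epsilon})$ and is supported in $|y-x|\le|x|/2$. So this term is $O(|x|^{-2+\epsilon}\log|x|)$ at $x$.
\end{proof}

\section{A linear system for the occupied states}\label{seclax}
Define
\[
\bM^<(x,z)=\int_{(-\infty,1)}\frac{d\bmu_x(E)}{E-z},\qquad
\bF=\bM^<+\diag\Big(-\frac2g,\ \rho-2\rho_0-\frac{2z}g\Big).
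\]
Put $F=F_{11}$ and $\tilde F=F-G$. Then $F$ is analytic off $(-\infty,1]$ and $\tilde F$ is analytic off $[1,\infty)$. Their free values are
\[
F_0=-\frac2g+\frac1\pi\int_0^1\frac{dp}{p^2-z},\qquad
\tilde F_0=F_0-G_0=-\frac2g-\frac1\pi\int_1^\infty\frac{dp}{p^2-z}.
\]
We have $\re F_0\le-2/g$ for $\re z\ge1$, and $\re\tilde F_0\le-2/g$ for $\re z\le1$. Moreover $\im F_0\ne0$ off the real axis, and $F_0<0$ on $(-\infty,-E_0]$. So $F_0$ has no zeros on or outside $\Gamma$, and $\tilde F_0$ has none on or inside $\Gamma$.

For $z=1+i\eta$ and $\ell=\log(1/\eta)$, direct integration gives
\begin{equation}\label{F0}
F_0=-\frac\ell{2\pi}+O(1),\qquad \tilde F_0=-\frac\ell{2\pi}+O(1),\qquad B:=\frac{F_0}{G_0}=\frac{i\ell}\pi+O(1).
\end{equation}
Set $\bS=\bF-B\bM$ and $S=S_{11}$.

\begin{proposition}\label{propS}
For $z\notin\R$ we have $\int UG'\,dy=0$ and $S=S_1+S_2$, where
\begin{equation}\label{S}
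\begin{split}
S_1(x)&=-\frac2g\int\sgn(x-y)\,U(y)\,\partial_y\big[G(x,y)^2\big]dy,\\
S_2(x)&=-\frac4g\,G(x)\int_x^\infty UG'\,dy .
\end{split}
\end{equation}
Moreover
\begin{equation}\label{trace}
\nu(x)=\frac2g\,\cI\Big[\frac{G_0}{F_0\tilde F_0}\,S(x)\Big].
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{meas}, and since $\frac{V-E}{E-z}=\frac{V-z}{E-z}-1$, the entries of $\bM^<$ satisfy
\[
(M_{11}^<)'=2M_{12}^<,\qquad (M_{12}^<)'=M_{22}^<+(V-z)M_{11}^<-\rho,\qquad (M_{22}^<)'=2(V-z)M_{12}^<-\rho' .
\]
Therefore $\bF$, and hence $\bS$, solves \eqref{sys} with $h=\frac2gV-2\nu=\frac2gU$.

Since $V\to0$ at infinity, $\bM(x,z)\to\bM_0(z)$ as $x\to\pm\infty$. So $\bmu_x$ converges vaguely to the free measure, which has no atom at $1$. It follows that $\bF\to\diag(F_0,zF_0)=B\bM_0$. Thus $\bS\to0$ at $\pm\infty$.

Introduce the bilinear form
\[
(\bX,\bY)=X_{11}Y_{22}+X_{22}Y_{11}-2X_{12}Y_{12}.
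\]
It is invariant under $\bX\mapsto T\bX T^T$ when $\det T=1$. We have $(\bK_+,\bK_-)=1$ and $(\bM,\bM)=-\frac12$, and the other pairings among $\bK_\pm,\bM$ vanish. Thus every symmetric $\bX$ satisfies
\begin{equation}\label{basis}
\bX=(\bX,\bK_-)\bK_++(\bX,\bK_+)\bK_--2(\bX,\bM)\bM .
\end{equation}
If $\bY$ solves \eqref{sys} with $h=0$, then $(\bS,\bY)'=-\frac2gUY_{11}'$. Now $\bK_\pm\to0$ at $\pm\infty$ and $\bM$ is bounded, so
\begin{equation}\label{coef}
\begin{gathered}
(\bS,\bK_-)=-\frac2g\int_{-\infty}^xU(u_-^2)',\qquad (\bS,\bK_+)=\frac2g\int_x^\infty U(u_+^2)',\\
(\bS,\bM)=-\frac2g\int_{-\infty}^xUG'=\frac2g\int_x^\infty UG' .
\end{gathered}
\end{equation}
This proves the first assertion.

As $z\to\infty$, $F/F_0=1+g\nu/(2z)+O(z^{-2})$. Cauchy's theorem outside and inside $\Gamma$ gives
\[
\cI[F/F_0]=-g\nu/2,\qquad \cI[\tilde F/\tilde F_0]=0 .
\]
Here we go around $z=1$ on a small half circle, to the right in the first integral and to the left in the second. On these half circles $|z-1||F|$ and $|z-1||\tilde F|$, respectively, tend to $0$ with the radius, because $\bmu_x$ has no atom at $1$. Finally,
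\[
\frac F{F_0}=\frac G{G_0}+\frac S{F_0},\qquad \frac{\tilde F}{\tilde F_0}=\frac G{G_0}+\frac S{\tilde F_0}.
\]
Subtracting gives \eqref{trace}.
\end{proof}

The formula \eqref{S} is quadratic in the Green function. The next lemma shows that $\bS$ nevertheless obeys a linear bound. It relies on the identity $\int UG'=0$, which links the two sides of the defect.

\begin{lemma}\label{lemlin}
For $z=1+i\eta$, $\|\bS(0,z)\|\le C(1+\|\bM(0,z)\|)$.
\end{lemma}
\begin{proof}
Let $L=\eta^{-1/2}$ and $\sigma=\begin{pmatrix}0&1\\1&0\end{pmatrix}$. Define
\[
\bP_-=\frac2g\int_{-L}^0U(y)\,T(0,y;z)\,\sigma\,T(0,y;z)^Tdy .
\]
Define $\bP_+$ by the same integral over $[0,L]$, and put $\bP=\bP_-+\bP_+$. These matrices are bounded, by \eqref{T} and Proposition \ref{propU}.

Insert \eqref{coef} into \eqref{basis} at $x=0$. By \eqref{G}, the region $|y|>L$ contributes at most $C\eta^{-\epsilon}L^{-1+\epsilon}\le C$. Since $(\sigma,\bY)=-Y_{11}'$ for homogeneous solutions, we get
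\begin{align*}
\bS&=(\bP_-,\bK_-)\bK_+-(\bP_+,\bK_+)\bK_--2(\bP_-,\bM)\bM+O(1)\\
&=\bP_--(\bP,\bK_+)\bK_-+O(1).
\end{align*}
In the same way, $\int UG'=0$ gives $(\bP,\bM)=O(1)$.

Let $J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$. Then $\bM J\vec u_\pm=\mp\frac12\vec u_\pm$. So the map $\bX\mapsto\bM J\bX-\bX J\bM$ sends $\bK_\pm$ to $\mp\bK_\pm$ and sends $\bM$ to $0$. By \eqref{basis},
\[
2(\bP,\bK_+)\bK_-=\bP+2(\bP,\bM)\bM+\bM J\bP-\bP J\bM .
\]
The right side is $O(1+\|\bM\|)$.
\end{proof}

\begin{theorem}\label{thmkey}
For $z\in\Gamma\setminus\{1\}$ we have $\|\bM(y,z)\|\le C\jp y^\epsilon$. Moreover
\begin{equation}\label{L1}
\|\nu\|_1\le C\int\jp y^{1/2}|U(y)|\,dy<\infty .
\end{equation}
\end{theorem}
\begin{proof}
Take $x=0$ and $z=1+i\eta$, and let $j(\eta)=\tr\im\bM$. By \eqref{F0} and Lemma \ref{lemlin},
\begin{equation}\label{rg}
\bM^<=\frac{i\ell}\pi\bM+O(1+\|\bM\|).
\end{equation}
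Since $0\le\im\bM^<\le\im\bM$, the imaginary part of \eqref{rg} gives $\ell\|\re\bM\|\le C(1+\|\bM\|)$. Hence $\|\bM\|\le C(1+j)$ for $\ell\ge C$. The real part of \eqref{rg} then gives
\[
\tr\re(\bM-2\bM^<)=\frac{2\ell}\pi j+O(1+j).
\]
Let $\mu=\tr\bmu_0$ and $s=|E-1|$. By the Herglotz representation, the left side equals
\[
\int_{s\le1}\frac s{s^2+\eta^2}\,d\mu(E)+O(1).
\]
Now define $I=\int_\eta^1j(\eta')\,d\eta'/\eta'$. Since $j(\eta)=\int\eta(s^2+\eta^2)^{-1}d\mu$,
\[
I=\int_{s\le1}\frac1s\arctan\frac s\eta\,d\mu(E)+O(1).
\]
Considering $s\le\eta$ and $s\ge\eta$ separately, one checks that
\[
\Big|\frac1s\arctan\frac s\eta-\frac\pi2\,\frac s{s^2+\eta^2}\Big|\le\frac{C\eta}{s^2+\eta^2}.
\]
Combining the last four displays, we find $I=\ell j+O(1+j)$. But $j=dI/d\ell$. So there is $C_1\le C$ such that
\[
(\ell-C_1)\frac{dI}{d\ell}\le I+C_1\qquad\text{for }\ell>C_1 .
\]
Thus $(I+C_1)/(\ell-C_1)$ is nonincreasing, and it is an upper bound for $j$. At $\ell=C_1+1$ it is at most $C$, by \eqref{G}. Hence $j\le C$ and $\|\bM(0,z)\|\le C$ for $\ell\ge C_1+1$. Conjugation and \eqref{G} cover the rest of $\Gamma$.

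For $|y|\le\eta^{-1/2}$ we now use $\bM(y)=T(y,0)\bM(0)T(y,0)^T$ and \eqref{T}. For $|y|>\eta^{-1/2}$ we use \eqref{G}. This proves the first assertion.

By \eqref{ward} on the right side of $\Gamma$, and by \eqref{G} on the other sides,
\[
\int|S_1(x)|\,dx\le\frac C\eta\int\jp y^\epsilon|U(y)|\,dy .
\]
On $\Gamma$ we have $|G_0/(F_0\tilde F_0)|\le C/\log^2(2/\eta)$, and $\int_0^1\eta^{-1}\log^{-2}(2/\eta)\,d\eta<\infty$. So the contribution of $S_1$ to \eqref{trace} obeys \eqref{L1}.

For $S_2$ we use $\int UG'=0$ when $x<0$. Then \eqref{G} and \eqref{Veta} give
\begin{equation}\label{S2}
\oint_\Gamma|S_2(x)|\,|dz|\le C\int_{|y|\ge|x|}\jp y^{-1+\epsilon}|U(y)|\,dy\le C\jp x^{-2+\epsilon}.
\end{equation}
Integrating the first inequality in $x$ completes the proof of \eqref{L1}.
\end{proof}

\section{Proof of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}
We use the following standard facts for real $V\in L^1(\R)$; see \cite{DT,Te}. Let $k$ range over a compact subset of $\{\im k\ge0\}\setminus\{0\}$.
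\begin{itemize}
\item The functions $f_\pm$ and $f_\pm'$ are continuous in $k$ and are $O(e^{\mp x\im k})$ on $\R$.
\item As $x\to\pm\infty$, $e^{\mp ikx}f_\pm\to1$ uniformly in $k$.
\item The function $t(k)$ is continuous away from the negative eigenvalues, and $G(x,y)=\frac{it(k)}{2k}f_+(x)f_-(y)$ for $x\ge y$.
\item For $k>0$, the $r_\pm$ are continuous and $|r_+|^2=|r_-|^2=1-|t|^2$.
\end{itemize}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
{\it Existence.} On the circle of length $L=(2n+1)\pi$, the free Fermi state has density exactly $\rho_0$. Restrict $W$ to $[-L/2,L/2]$ and minimize
\[
\Tr(H_0-1)\gamma+\int W\rho_\gamma+\frac12\int(\rho_\gamma-\rho_0)\,w*(\rho_\gamma-\rho_0)
\]
over $0\le\gamma\le1$. The functional is convex and controls $\Tr(H_0+1)\gamma$, and $H_0$ has compact resolvent. So there is a minimizer $\gamma_L$. Put $\nu_L=\rho_{\gamma_L}-\rho_0$ and $V_L=W+w*\nu_L$. By the first variation, $\gamma_L$ is a Fermi state of $H_L=H_0+V_L$.

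Comparison with the free state gives $\|w*\nu_L\|_2^2\le C\|W\|_1\|\nu_L\|_\infty$. As in Proposition \ref{propcoul}, $\nu_L$ and $V_L$ are then bounded uniformly in $L$. Hence $(H_0+1)\gamma_L(H_0+1)$ is uniformly bounded, and the kernels $\gamma_L(x,y)$ are uniformly bounded and uniformly Lipschitz. Along a subsequence they converge locally uniformly to the kernel of an operator $0\le\gamma\le1$. Then $V_L\to V=W+w*(\rho_\gamma-\rho_0)$ locally uniformly.

It follows that $\langle u,f(H_L)u\rangle\to\langle u,f(H)u\rangle$ for $f\in C_c(\R)$ and compactly supported $u$. Approximating the indicators of $(-\infty,1)$ from below and of $(-\infty,1]$ from above, we see that $\gamma$ is a Fermi state of $H$.

{\it Uniqueness.} For two bounded solutions, $V_1-V_2=w*(\rho_1-\rho_2)$. By \eqref{mono} and \eqref{pos}, $\|\phi(V_1-V_2)\|_2^2\le C\|\phi'\|_2^2$. Dilating $\phi$ gives $V_1=V_2$. Then $\gamma_1=\gamma_2$, because $1$ is not an eigenvalue.

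{\it Reflection.} By Theorem \ref{thmkey} and Proposition \ref{propU}, both $\nu$ and $V=U+g\nu$ are integrable. By dominated convergence, \eqref{S} and $\int UG'=0$ remain valid at $z=k^2+i0$ for $k>0$, $k\ne1$. As $x\to+\infty$, \eqref{S} gives
\begin{equation}\label{Sa}
S(x)=\frac{a(k)}{2gk^2}e^{2ikx}+o(1),
\end{equation}
with $a(k)$ as in \eqref{exact}. Also $G(x)=G_0(1+r_+e^{2ikx})+o(1)$.

For $k>1$, the point $k^2$ lies in the domain of analyticity of $F$, and $F(x,k^2)\to F_0(k^2)$. So
\[
S=F-BG=-F_0r_+e^{2ikx}+o(1).
\]
For $k<1$, we likewise have $\tilde F(x,k^2)\to\tilde F_0(k^2)$. So
\[
S=\tilde F-(B-1)G=-\tilde F_0r_+e^{2ikx}+o(1).
\]
In the respective ranges, $F_0$ and $\tilde F_0$ both equal $-\frac2g(1+g\chi(2k))$. Comparison with \eqref{Sa} proves \eqref{exact}.

The function $a$ is continuous at $k=1$, and $\chi(2k)\sim\frac1{4\pi}\log\frac1{|k-1|}$. This gives \eqref{refl} with
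\begin{equation}\label{b}
b_+=\pi a(1)/g .
\end{equation}
The statement for $r_-$ follows from the reflection $x\mapsto-x$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
The last assertion is Proposition \ref{propU}. By symmetry it suffices to let $x\to+\infty$ in \eqref{trace}. In this proof, constants may depend on $V$.

The contribution of $S_2$ is $O(x^{-2+\epsilon})$ by \eqref{S2}. On $\Gamma$, the Jost bounds give $|\partial_y[G(x,y)^2]|\le Ce^{-c\eta|x-y|}$. So the part $|y|>x/2$ of $S_1$ contributes at most
\[
C\int_{|y|>x/2}\frac{|U(y)|}{\jp{x-y}}\,dy\le Cx^{-2+\epsilon}.
\]
The remaining part is
\[
S_*(x,z)=\frac{t(k)^2f_+(x,k)^2}{2gk^2}\int_{|y|\le x/2}U\,(f_-^2)'\,dy=O(e^{-c\eta x}).
\]
Only the right side of $\Gamma$ matters, and its two halves are related by conjugation. Hence
\[
\nu(x)=-\frac2{\pi g}\re\int_0^1\frac{G_0S_*}{F_0\tilde F_0}\Big|_{z=1+i\eta}d\eta+O(x^{-2+\epsilon}).
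\]
Put $\eta=s/x$, so that $k=1+is/(2x)+O(s^2/x^2)$. For fixed $s$, as $x\to\infty$,
\[
e^{-2ix}S_*\to\frac{a(1)}{2g}e^{-s},\qquad \frac{G_0}{F_0\tilde F_0}\log^2x\to2\pi^2i .
\]
The second limit follows from \eqref{F0}. The product of the two left sides is bounded by $C(1+s)^2e^{-cs}$. Dominated convergence therefore gives
\[
\nu(x)=\frac{2\pi}{g^2}\,\frac{\im(a(1)e^{2ix})+o(1)}{x\log^2x}.
\]
Now use \eqref{b}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
(1) For $|\lambda|\le1$, the constants in Sections 2--5 do not depend on $\lambda$. By \eqref{born} and $V_\eta\le C\eta^{-1/2}\|V\|_2$, we have $\|\nu\|_\infty\le C\|V\|_2$. Then \eqref{l2} gives $\|V\|_2^2\le C\lambda^2+C|\lambda|\|V\|_2$. Hence $\|V\|_2$, $\|\nu\|_\infty$ and $\|U\|_\infty$ are all $O(\lambda)$.

By Proposition \ref{propU}, \eqref{L1} and dominated convergence, $\|\nu\|_1$, $\|\nu\|_2$ and $\|V\|_1$ tend to $0$ with $\lambda$. So $t(1)\to1$, and $f=f_-(\cdot,1)$ tends to $e^{-ix}$ uniformly, together with its derivative.

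Let $w_1=w-g\delta$. Then
\[
\int U(f^2)'=\lambda\int W(f^2)'+\int\nu\;w_1*(f^2)' .
\]
The first term is $-2i\lambda\hat W(2)+o(\lambda)$. For the second, fix $x$ and let $f_0$ solve $-f_0''=f_0$ with the same Cauchy data as $f$ at $x$. Then $(f_0^2)'$ is a combination of $e^{\pm2iy}$, so $w_1*(f_0^2)'=0$. Duhamel's formula gives
\[
|w_1*(f^2)'(x)|\le C\int\Big(\int_{|y-x|\le|s|}|V(y)|\,dy\Big)d|w|(s).
\]
The right side has $L^2$ norm at most $C\|V\|_2$. So the second term is $O(\|\nu\|_2\|V\|_2)=o(\lambda)$, and \eqref{b} proves (1).

(2) Here $U=W$. Suppose that $b_+=0$, and take $k=1$. Then $\int W(f_-^2)'=0$, and the same holds for $\overline{f_-}^{\,2}$. Since $r_-(1)=0$, we have $G=\frac i2|f_-|^2$. The identity $\int WG'=0$ extends to $k=1$ by continuity, so $\int W(|f_-|^2)'=0$. Hence
\begin{equation}\label{zero}
\int W(u_1u_2)'=0
\end{equation}
for any two solutions $u_1,u_2$ at energy $1$.

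Dilating $\phi$ in \eqref{mono} gives $\int V\nu\le0$. So $\|g\nu\|_2\le\|W\|_2$ and $\|V\|_2\le2\|W\|_2$. Put $K=\int_{-d}^d|V-1|$. Then
\[
dK\le2d^2+3d^{3/2}\|W\|_2\le\tfrac3{100}.
\]
Choose $\vec u_1(0)=(1,0)^T$ and $\vec u_2(0)=(0,1)^T$. On $[-d,d]$ the Volterra equations give $|u_1|\le2$, $|u_1'|\le2K$ and $|u_2|\le2d$. By the Wronskian identity,
\[
(u_1u_2)'=1+2u_1'u_2\ge1-8dK>0\qquad\text{on }[-d,d].
\]
This contradicts \eqref{zero}.
\end{proof}

\end{document}
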